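\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Ess}{\mathrm{Ess}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}

\title[Ergodic $\Z$-covers]{Ergodicity of recurrent $\Z$-covers of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

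\begin{document}
\begin{abstract}
We show that, outside finitely many proper orbit closures in each stratum of genus at least three, every recurrent $\Z$-cover of a translation surface is ergodic in almost every direction. The cover may be branched over any finite set, or not at all. In genus two, where Fr\k{a}czek and Ulcigrai found non-ergodic unramified covers, the same holds for all ramified covers. Over an arbitrary surface, a recurrent $\Z$-cover is ergodic in almost every direction once its number of branch points exceeds a bound depending only on the genus. An appendix contains the counting argument needed for unramified covers.
\end{abstract}
\maketitle

\section{Introduction}
By the theorem of Kerckhoff, Masur and Smillie, almost every direction on a compact translation surface is ergodic \cite{KMS}. A basic problem about infinite translation surfaces is to find the $\Z$-covers for which this remains true. Recurrence is necessary, and Hooper and Weiss showed that it holds in almost every direction exactly when the homology class defining the cover has zero holonomy \cite{HoW}. Such covers are called \emph{recurrent}. Ergodicity in almost every direction is known for the infinite staircase \cite{HHW}, and for covers with a lattice Veech group and an infinite strip \cite{HuW}. Ralston and Troubetzkoy proved it for generic ramified covers, and for some explicit staircases, over square-tiled surfaces with a single-cylinder direction \cite{RT}. Further results rely on vanishing Lyapunov exponents \cite{FS} or on symmetry \cite{BT}. In each case a special feature keeps the ergodic sums bounded along a sequence of times, whereas in higher genus these sums usually grow like a power of time.

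In the other direction, Fr\k{a}czek and Ulcigrai proved that every unramified recurrent $\Z$-cover of a square-tiled surface of genus two is non-ergodic in almost every direction \cite{FU}. The same is true of many wind-tree models \cite{FU,FH}. This left it unclear which behavior is the rule.

In this article we show that the rule is ergodicity. Our main result is Theorem~\ref{main}: \emph{each component of a stratum of genus at least three contains a finite union $\cE$ of proper orbit closures such that every connected recurrent $\Z$-cover of every surface outside $\cE$ is ergodic in almost every direction. In genus two the same holds for every ramified cover.} The set $\cE$ is closed, has measure zero, and contains a vanishing proportion of the square-tiled surfaces. It does not depend on the cover, and nothing is assumed about the number or position of the branch points. The examples of \cite{FU} show that neither $\cE$ nor the restriction in genus two can be omitted. We know of no earlier example of an unramified cover with a positive Lyapunov exponent which is ergodic in almost every direction.

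On the way we prove a result with no exceptional surfaces, Theorem~\ref{many}: \emph{over any surface of genus $g$, every connected recurrent $\Z$-cover with at least $k(g)$ branch points is ergodic in almost every direction.}

We do not try to bound the ergodic sums. The level reached in the cover is a sum of contributions from successive scales. Since the second Lyapunov exponent is less than one, part of the scales already gives this sum almost all the entropy that its size permits. Its law is therefore nearly invariant under the translations produced by the remaining scales. These translations are large, but a branch point yields a small combination of them. Without branch points, positivity of the third exponent serves the same purpose, and this is where genus three is needed.

The closest results allowing polynomial deviations concern real-valued skew products over interval exchanges. Chaika and Robertson proved ergodicity for almost every step function of mean zero over a linearly recurrent exchange \cite{CR}, and Argentieri, Berk and Trujillo did so over almost every exchange \cite{ABT}. There the cocycle is chosen at random. Here the surface and the cover are fixed and only the direction varies.

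\section{Translation surfaces}\label{background}

Throughout, $M$ is a compact connected translation surface of area one and genus $g\ge2$. A \emph{marked surface} is a pair $X=(M,\Sigma)$, where $\Sigma$ is a finite set containing the cone points. Separatrices and saddle connections are taken relative to $\Sigma$. The intersection pairing $\langle\cdot,\cdot\rangle$ identifies $H_1(M,\Sigma;\Z)$ with the dual of $H_1(M\setminus\Sigma;\Z)$. Connected $\Z$-covers $\tilde X$ of $M\setminus\Sigma$ thus correspond to primitive classes $\gamma\in H_1(M,\Sigma;\Z)$: a loop $w$ lifts to a path from $\tilde x$ to $R^{\langle\gamma,w\rangle}\tilde x$, where $R$ generates the deck group. All our covers are connected.

Let $\sigma_p$ be the pairing of $\gamma$ with a small loop around $p\in\Sigma$. Up to sign, it is the coefficient of $p$ in $\partial\gamma$. We call $p$ a \emph{branch point} if $\sigma_p\ne0$, and the cover \emph{ramified} if it has one. Given a cover, we always take $\Sigma$ to consist of the cone points and the branch points. The cover is \emph{recurrent} if $\hol(\gamma)=(\int_\gamma dx,\int_\gamma dy)$ vanishes.

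Let $\varphi_t$ be the vertical flow, on $X$ or on $\tilde X$. The group $\Ess$ of \emph{essential values} consists of the $\sigma\in\Z$ such that $R^\sigma$ preserves every $\varphi_t$-invariant subset of $\tilde X$ up to measure zero \cite{Sch}. If $\Ess$ contains $\sigma\neq0$, invariant sets descend to the compact connected surface $\tilde X/R^{\sigma\Z}$. By \cite{KMS}, it follows that \emph{in almost every direction the flow on $\tilde X$ is ergodic as soon as $\Ess\ne\{0\}$}.

\begin{lemma}\label{disjoint}
Suppose that $\varphi_t$ is ergodic on $X$ and $\Ess=\{0\}$. For every finite $F\subset\Z\setminus\{0\}$ there is an invariant set $A\subset\tilde X$ such that $\bigcup_nR^nA$ has full measure and $A\cap R^\sigma A=\emptyset$ for all $\sigma\in F$.
\end{lemma}
\begin{proof}
By ergodicity on $X$, the translates of any invariant set of positive measure cover almost all of $\tilde X$. For $\sigma\ne0$ there is an invariant set $A_0$ such that $A_0\setminus R^\sigma A_0$ has positive measure, and this difference is disjoint from its image under $R^\sigma$. Intersect suitable translates of these sets over $\sigma\in F$.
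\end{proof}

Put $g_t=\left(\begin{smallmatrix}e^t&0\\0&e^{-t}\end{smallmatrix}\right)$ and $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and let $P$ be the group they generate. The vertical flow of $u_sX$ is the flow of $X$ in direction $(-s,1)$. Let $H^{(0)}$ be the kernel of $\hol$ on $H_1(M;\R)$. We write $\cH$ for a component of a stratum of unmarked surfaces of area one, and $\mu$ for its Masur--Veech probability measure. As usual, we pass to finite covers of strata when needed to avoid orbifold points. We use the following results. The first two also apply to strata of marked surfaces (see \cite{LMW,AW}).

\begin{itemize}
\item[(F1)] \cite{EM,EMM} The $SL_2(\R)$-orbit closure of $X$ is an \emph{affine manifold}: it is linear in period coordinates and carries an ergodic invariant probability measure $\nu_X$ induced by Lebesgue measure. These \emph{affine measures} are all the ergodic $SL_2(\R)$-invariant probability measures, and there are countably many. Every closed invariant set is a finite union of affine manifolds. The affine measures on a stratum form a compact set, and if $\nu_j\to\nu$ then $\supp\nu_j\subset\supp\nu$ for large $j$.
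\item[(F2)] \cite{CE} For every $X$ and almost every $s$, the ray $g_tu_sX$, $t\ge0$, equidistributes for $\nu_X$.
\item[(F3)] The top Lyapunov exponent of $g_t$ on $H^{(0)}$ is less than one for every affine measure \cite{Fo}, and depends continuously on the measure \cite{BEW}. For $\mu$ the nonnegative exponents on $H_1(M;\R)$ satisfy $1=\lambda_1>\lambda_2>\dots>\lambda_g>0$ \cite{Fo,AV}. We denote the first two Oseledets lines by $E_1$ and $E_2\subset H^{(0)}$.
\item[(F4)] Let $\mathbf H$ be either $H^{(0)}$ or, if $g\ge3$, the kernel $\Lambda^2_0$ of the intersection form on $\Lambda^2H^{(0)}$. Over $\mu$ the algebraic hull of the $SL_2(\R)$-action on $H^{(0)}$ is the full symplectic group \cite[Thm.~1.2]{EFW}, so $\mathbf H$ has no nontrivial measurable invariant subbundle. Hence every $P$-invariant lift of $\mu$ to the projective bundle of $\mathbf H$ is carried by the top Oseledets space \cite[Thm.~1.3]{BEW}.
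\end{itemize}

Call $X$ \emph{generic} if it has no horizontal or vertical saddle connection, its vertical flow is ergodic, and $g_tX$, $t\geq 0$, equidistributes for $\nu_X$. If $X$ has no horizontal saddle connection, which can be arranged by a rotation, then $u_sX$ is generic for almost every $s$. For generic $X$ and $\tau>0$ the sequence $g_{n\tau}X$ also equidistributes. Indeed, a limit measure $\nu'$ is $g_\tau$-invariant and satisfies $\frac1\tau\int_0^\tau g_t\nu'\,dt=\nu_X$, and $\nu_X$ is ergodic for $g_\tau$ by Moore's theorem.

For $v\in H_1(M,\Sigma;\R)$ let $\|v\|_X$ be the infimum of the flat lengths of the real cycles representing $v$. This norm depends continuously on $X$. We write $\|v\|_t=\|v\|_{g_tX}$, so that $\|v\|_t\le e^{|t-t'|}\|v\|_{t'}$.

\begin{lemma}\label{exponent}
There is $\lambda^*<1$, depending only on $g$, such that $\|v\|_t\le e^{(\lambda^*+o(1))t}$ as $t\to\infty$ whenever $X$ is generic and $\hol(v)=0$.
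\end{lemma}
\begin{proof}
Let $\lambda^*\in[0,1)$ be the largest top exponent on $H^{(0)}$ of an affine measure in genus $g$; it exists by (F1) and (F3). The quotient of $\ker(\hol)\subset H_1(M,\Sigma;\R)$ by $H^{(0)}$ embeds in $H_0(\Sigma;\R)$, where the action is trivial. So the top exponent of $\nu_X$ on $\ker(\hol)$ is at most $\lambda^*$. The logarithm $f_T$ of the norm of $g_T$ on this bundle is bounded and continuous, and subadditivity gives $f_t(X)\le\frac1T\int_0^tf_T(g_\tau X)\,d\tau+O(T)$. Divide by $t$, let $t\to\infty$, and then let $T\to\infty$.
\end{proof}

We next recall the zippered rectangles construction \cite{V,Y}. Suppose that $X$ has no horizontal or vertical saddle connection, and fix a horizontal separatrix $J$ pointing to the right. An initial segment of $J$ is \emph{admissible} if some vertical separatrix, followed from $\Sigma$, reaches its right endpoint before meeting its interior. For $t\in\R$ let $I_t$ be the longest admissible segment of length at most $e^{-t}$. Let $V_t$ be the union of the vertical separatrices, each followed until it meets the interior of $I_t$. The complement of $I_t\cup V_t$ consists of $d=2g+|\Sigma|-1$ open rectangles $Q_{t,a}$. The loops $c_{t,a}$ which cross $Q_{t,a}$ upwards and close up along $I_t$ form a basis of $H_1(M\setminus\Sigma;\Z)$. The rectangles of $g_\tau X$ at time $t$ are those of $X$ at time $t+\tau$.

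\begin{definition}
Regard $X$ with its area $\PP$ as a probability space. For $x\in X$ let $a_t$ be the label of the rectangle $Q_{t,a}$ containing $x$, and let $x_t\in I_t$ be the point of its base below $x$. For $t\le t'$ let $w_{t,t'}\in H_1(M\setminus\Sigma;\Z)$ be the class of the loop which goes up from $x_{t'}$ to $x_t$ and returns along $I_t$. Given a cover, put $S_{t,t'}=\langle\gamma,w_{t,t'}\rangle$.
\end{definition}

Clearly $w_{t,t''}=w_{t,t'}+w_{t',t''}$. For $t\le t'$ we have $I_{t'}\subset I_t$ and $V_t\subset V_{t'}$. Thus $I_t$ cuts each $Q_{t',a'}$ into \emph{slabs} of full width, each slab is a subrectangle of full height of some $Q_{t,a}$, and $w_{t,t'}$ is constant on each slab. Within $Q_{t,a}$, the labels and classes at times before $t$ therefore depend only on the ordinate, and those at times after $t$ only on the abscissa. This is a \emph{Markov property}: given the labels at times $t_1<\dots<t_n$, the classes $w_{t_i,t_{i+1}}$ are independent, and the law of each depends only on its two end labels.

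For a given $t$ and a given affine measure, almost every $X$ has no admissible segment of length exactly $e^{-t}$, since such times are countable along each geodesic. Near such a surface the rectangles $Q_{t,a}$ vary continuously. We use this to replace conditions on finitely many times by open conditions. A condition on a surface is always imposed for all choices of $J$. An open set satisfies it if all its members without horizontal or vertical saddle connections do.

\begin{lemma}\label{size}
Let $X$ be generic. As $N\to\infty$, uniformly in $v$ and in $t\le t'$ in $[0,N]$, the rectangles $Q_{t,a}$ have heights $e^{t+o(N)}$, and
\[|\langle v,c_{t,a}\rangle|,\ |\langle v,w_{t,t'}\rangle|\le e^{o(N)}\max_{\tau\in[0,N]}\|v\|_\tau .\]
For any affine measure, the same holds for almost every $X$ with $[-N,0]$ in place of $[0,N]$.
\end{lemma}
\begin{proof}
Choose $C$ and an open set of positive measure on which the heights at time $0$ lie in $[1/C,C]$ and $|\langle v,c_{0,a}\rangle|\le C\|v\|$. Increasing $C$, we may count time $0$ as a visit of $g_tX$ to this set. By equidistribution, each $t$ in the interval lies between two visits $t^-\le t\le t^+$ with $t^+-t^-=o(N)$. The least and the greatest height are nondecreasing in $t$, which gives the first claim. It follows that $c_{t,a}$ is a sum of at most $e^{o(N)}$ loops $c_{t^-,b}$, and that $w_{t,t'}$ is a sum of at most $e^{o(N)}$ loops $c_{t,a}$ when $t'\le t+1$. Now add over unit steps.
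\end{proof}

\begin{lemma}\label{generate}
Let $X$ have no horizontal or vertical saddle connection. There is a basis $c_1,\dots,c_d$ of $H_1(M\setminus\Sigma;\Z)$ with the following property for all large $D$. For all $a,a',i$, the variable $w_{0,D}$ takes on $\{a_0=a,\ a_D=a'\}$ two values which differ by $c_i$.
\end{lemma}
\begin{proof}
The upward separatrix adjacent to $J$ is dense, so it enters each $Q_{0,a}$. Hence there are $t$ and $r_a>0$ such that $I_t$ flows isometrically for time $\max r_a$ and $\varphi_{r_a}I_t\subset Q_{0,a}$. Put $c_i=c_{t,i}$. Let $y$ lie in the base of $Q_{t,i}$, let $y'$ be its first return to $I_t$, and put $x=\varphi_{r_a}y$ and $x'=\varphi_{r_a}y'$. The vertical segment from $x$ to $x'$, closed up inside $Q_{0,a}$, is homologous to $c_i$. By minimality, for large $D$ every $Q_{D,a'}$ contains such a segment, and then $w_{0,D}(x')-w_{0,D}(x)=c_i$.
\end{proof}

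For $0\le t_0<N$ put $Z=(a_{t_0},S_{t_0,N},a_N)$. Let $m$ be the law of $Z$, and $m^\sigma$ the law of $Z+(0,\sigma,0)$. Let $\varsigma_{t_0,N}$ be the spectral measure of the unit vector $\sqrt m\in\ell^2$ for the shift in the middle coordinate. It is a probability measure on $\T=\R/\Z$, and
\begin{equation}\label{hellinger}
\int_\T|1-e^{2\pi i\sigma\xi}|^2\,d\varsigma_{t_0,N}(\xi)=\big\|\sqrt m-\sqrt{m^\sigma}\big\|_2^2\le\|m-m^\sigma\|_1 .
\end{equation}
The following zero--two law is our source of essential values.

\begin{lemma}\label{zerotwo}
Let $X$ be generic and $\sigma\ne0$. If for every $t_0$ there is $N>t_0$ for which the integral in \eqref{hellinger} is at most $1$, then $\Ess\ne\{0\}$.
\end{lemma}
\begin{proof}
Otherwise take $A$ from Lemma~\ref{disjoint} with $F=\{\sigma\}$. Fix a lift of $I_0$, and let $\tilde x_t$ be the lift of $x_t$ to it. Then $\tilde x_{t'}$ and $R^{S_{t,t'}}\tilde x_t$ lie on the same orbit. Choose a measurable function $n$ of $x_0$ with $R^n\tilde x_0\in A$.

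Each slab cut from $Q_{t_0,a}$ by $I_0$ is defined by confining $x_0$ to an interval of length at most $e^{-t_0}$. So for large $t_0$ the function $n$ agrees, with probability at least $0.99$, with a function $n'$ which is constant on slabs. With at least this probability, $R^{n'-S_{0,t_0}}\tilde x_{t_0}\in A$. Given $a_{t_0}$, the slab is independent of $x_{t_0}$. Choosing the best slab in each rectangle, we find integers $k(a)$ with $\PP(R^{k(a_{t_0})}\tilde x_{t_0}\in A)\ge0.99$.

For $N>t_0$ put $f(a,l,a')=\PP(R^{k(a)-l}\tilde x_N\in A\mid a_N=a')$. Given $a_N$, the variables $Z$ and $x_N$ are independent, so $m(f)\ge0.99$. Since $A\cap R^\sigma A=\emptyset$, we have $f(a,l,a')+f(a,l+\sigma,a')\le1$, so $m^\sigma(f)\le0.01$. By Cauchy--Schwarz,
\[\textstyle\sum\sqrt{m\,m^\sigma}\le\sqrt{m(f)m^\sigma(f)}+\sqrt{m(1-f)m^\sigma(1-f)}\le0.2 .\]
The integral in \eqref{hellinger} is then at least $1.6$ for all $N>t_0$, a contradiction.
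\end{proof}

\section{Many Branch Points}

In this section the base surface is arbitrary. We first show that a large set of marked points is dense most of the time, wherever the points lie initially. Let $h(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta)$.

\begin{lemma}\label{dense}
For every $g$ and $\epsilon>0$ there is $k$ with the following property. If $X$ has genus $g$ and at least $k$ marked points which are not cone points, then with $\nu_X$-probability greater than $1-\epsilon$ these points meet every open ball of radius $\epsilon$.
\end{lemma}
\begin{proof}
Suppose that $X_n$ are counterexamples over the same $\cH$, with $k_n\to\infty$ such points. Under $\nu_{X_n}$ we obtain a random pair $(M,\zeta)$, where $M\in\cH$ and $\zeta$ is the uniform probability measure on these points. Choosing two distinct points at random gives an invariant probability measure $\omega_n$ on the stratum $\cH''$ with two additional marked points. By (F1), the invariant probability measures on a stratum form a tight family. So along a subsequence the random pairs converge in law to some $(M,\zeta)$, and $\omega_n$ converges to an invariant probability measure $\omega$ on $\cH''$. This measure is the expectation of $\delta_M\otimes\zeta\otimes\zeta$. It gives no mass to the diagonal, so $\zeta$ is almost surely nonatomic.

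By (F1), $\omega$ is a countable combination of affine measures. Consider an affine manifold in $\cH''$ whose fibers over $\cH$ have complex dimension at most one. Each fiber is a countable union of sets of pairs $(p,q)$ satisfying a nontrivial equation $ap+bq=c$ in flat coordinates. Such sets are null for $\zeta\otimes\zeta$, so this manifold is null for $\omega$. For the other affine manifolds, each nonempty fiber is open and closed in the connected set of pairs of distinct regular points, and the conditional measure on it is $\text{area}\otimes\text{area}$.

Hence the conditional expectation of $\zeta\otimes\zeta$ given $M$ is $\text{area}\otimes\text{area}$. For continuous $f$, the variable $\zeta(f)$ then has conditional mean $\int_Mf$ and conditional variance zero. So $\zeta$ is almost surely the area. The condition that $\supp\zeta$ meets every open $\epsilon$-ball is open, so its probability tends to one along the subsequence, a contradiction.
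\end{proof}

\begin{lemma}\label{count}
Let $\mathcal R\subset\Z$ have diameter less than $2^N$. Suppose that for each $n\in\mathcal R$ there are at most $b$ integers $j\geq 0$ such that $\mathcal R$ meets $[n+2^j,n+2^{j+1})$. Then $|\mathcal R|\le\sum_{i\le b}\binom Ni$.
\end{lemma}
\begin{proof}
This is clear if $N=0$ or $b=0$. Otherwise split $\mathcal R$ into the elements $n\le\max\mathcal R-2^{N-1}$ and the rest. Both parts have diameter less than $2^{N-1}$. The first satisfies the hypothesis with $b-1$, because each of its elements has lost the value $j=N-1$. Conclude by induction.
\end{proof}

\begin{theorem}\label{many}
For every $g\ge2$ there is $k(g)$ such that every recurrent $\Z$-cover with at least $k(g)$ branch points, over any translation surface of genus $g$, is ergodic in almost every direction.
\end{theorem}
\begin{proof}
Choose $\beta\in(0,1/2)$ with $h(\beta)<(1-\lambda^*)\log2$, and put $\delta=\beta/(100g)$. Let $k(g)$ exceed by $2g$ the number given by Lemma~\ref{dense} for $\epsilon=\delta/4$. It suffices to reach a contradiction when $X$ is generic and $\Ess=\{0\}$.

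Let $\mathcal O$ be the open set of surfaces on which the regular marked points meet every open ball of radius $\delta/4$, and no saddle connection has holonomy in $[-\delta',\delta']\times[-2,2]$. For small $\delta'<\delta/2$ we have $\nu_X(\mathcal O)>1-\beta/10$. Put $Y_j=g_{j\log2}X$. Say that $x\in X$ is \emph{blocked at scale $j$} if $Y_j\in\mathcal O$ and, on $Y_j$, the point $x$ is the lower left corner of an immersed rectangle $[0,\delta]\times[0,2]$ without cone points.

Take $A$ from Lemma~\ref{disjoint}, with $F$ the set of nonzero $\pm\sigma_p$. We may assume that $A$ is a union of orbits. The lifts of the rectangles $Q_{0,a}$ based on one lift of $I_0$ form a fundamental domain $\mathcal D$, which we choose to meet $A$ in positive measure and identify with $X$. Let $\psi_z$ be the horizontal flow. By the theorems of Lebesgue and Egorov, there is a set $A'\subset A\cap\mathcal D$ of positive measure such that
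\[\rho^{-1}\big|\{z\in[0,\rho]:\psi_z\tilde x\in A\}\big|\to1\qquad(\rho\to0)\]
uniformly for $\tilde x\in A'$. We may assume that the horizontal and vertical leaves through $A'$ avoid $\Sigma$.

We claim that for all large $j$,
\begin{equation}\label{noreturn}
\tilde x\in A'\text{ blocked at scale }j\quad\Longrightarrow\quad\varphi_n\tilde x\notin A'\ \text{ for }2^j\le n<2^{j+1}.
\end{equation}
Suppose that $\varphi_n\tilde x\in A'$, and consider the part $[0,\delta]\times[0,2^{-j}n]$ of the rectangle. By the definition of $\mathcal O$, its leftmost marked point $p$ has abscissa $z_1<\delta/2$, and all its other marked points have abscissa greater than $z_1+\delta'$. For $2^jz\in(z_1,z_1+\delta')$ we therefore have
\[\varphi_n\psi_z\tilde x=R^{\pm\sigma_p}\psi_z\varphi_n\tilde x .\]
If $j$ is large, both $\psi_z\tilde x$ and $\psi_z\varphi_n\tilde x$ lie in $A$ for most such $z$. Since $p$ is a branch point, this contradicts the choice of $A$ and proves \eqref{noreturn}.

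Next we show that most scales are blocked. Suppose that $Y_j\in\mathcal O$, and let $G_j$ be the set of lower left corners of immersed rectangles $[0,\delta]\times[0,3]$ in $Y_j$ without cone points. The cone points have at most $4g-4$ incoming vertical separatrices, so $\PP(G_j)\ge1-12g\delta$. For $0\le t\le2^j$ all points of $\varphi_tG_j$ are blocked at scale $j$. By the mean ergodic theorem on $X$,
\[2^{-j}\int_0^{2^j}\PP(A'\cap\varphi_tG_j)\,dt=\PP(A')\PP(G_j)+o(1).\]
So for large $N$ the mean over $A'$ of the number of unblocked scales $j<N$ is at most $(\beta/10+12g\delta+o(1))N<\beta N/4$. The set $A''\subset A'$ of points with at most $\beta N/2$ unblocked scales $j<N$ has measure at least $\PP(A')/2$.

By invariance of the area, some $x\in X$ has $\varphi_nx\in A''$ for at least $2^{N-1}\PP(A')$ integers $n\in[0,2^N)$. By Lemma~\ref{size}, this orbit segment is covered by two passages through rectangles of a time $t=N\log2+o(N)$. By Lemmas~\ref{exponent} and~\ref{size}, a lift of it meets at most $2^{(\lambda^*+o(1))N}$ translates of $\mathcal D$. So for some lift $\tilde x$ the set $\mathcal R$ of integers $n\in[0,2^N)$ with $\varphi_n\tilde x\in A''\subset\mathcal D$ has at least $2^{(1-\lambda^*-o(1))N}$ elements. On the other hand, \eqref{noreturn} and Lemma~\ref{count} give $|\mathcal R|\le\sum_{i\le\beta N}\binom Ni\le e^{h(\beta)N}$ for large $N$. This contradicts the choice of $\beta$.
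\end{proof}

Comparing the two sides of a discontinuity is a classical way to find essential values, and is the method of \cite{RT}. The idea of combining it with recurrence and density points, in place of a Koksma inequality, is due to Chaika and Robertson \cite{CR}.

\section{Entropy Estimates}

Fix $\cH$, and fix $\alpha$ with $\lambda_2<\alpha<1$. In this section $\nu$ is an affine measure on a stratum of marked surfaces which projects to $\mu$.

\begin{definition}\label{spread}
Let $\epsilon,L>0$ and $\ell=\alpha L$. For $\|v\|_X=1$ put $\zeta=\langle v,w_{-\ell,0}\rangle$, and let $\zeta'$ be an independent copy of $\zeta$. The pair $(X,[v])$ is \emph{$(\epsilon,L)$-spread} if
\[\|v\|_{-L}>e^{-\ell},\qquad\max|\zeta|<e^{\epsilon\ell},\qquad\PP\big(|\zeta-\zeta'|\le2e^{-\ell}\big)<e^{-(1-\epsilon)\ell}.\]
\end{definition}

Informally, the times in $[-\ell,0]$ randomize all the binary digits that $v$ gains during the longer interval $[-L,0]$.

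\begin{proposition}\label{transversal}
For every $\epsilon>0$ and $\nu$-almost every $X$, the pair $(X,E_2)$ is $(\epsilon,L)$-spread for all large $L$.
\end{proposition}
\begin{proof}
For $v\in E_2$ we have $\|v\|_{-t}=e^{-\lambda_2t+o(t)}$. This gives the first inequality and, with Lemma~\ref{size}, the second.

For the third, write $(\mathbf x,\mathbf y)$ for the horizontal and vertical periods. Work in a small chart of $\supp\nu$ in which the surfaces have a common triangulation and the rectangles $Q_{0,a}$ vary continuously. A leaf $\{\mathbf y=\text{const}\}$ is an open subset of an affine space, on which the conditional measure of $\nu$ is equivalent to Lebesgue measure. Fix a leaf on which almost every point satisfies the conclusions of Oseledets' theorem and of Lemma~\ref{size} for negative times. We treat almost every point of this leaf.

A \emph{strand} is either the base of a rectangle $Q_{0,a}$ or a crossing of it by $J$. Number the strands, the bases first and the others in their order along $J$. The $i$th strand lies at height $y_i$ in a rectangle with label $b_i$. Let $w_i$ be the value of $w_{-\ell,0}$ just above it, for any $\ell$ such that $I_{-\ell}$ contains it. The gluing of the vertical sides of the rectangles is determined by $\mathbf y$, so the sequence $(b_i,y_i,w_i)$ is constant on the leaf. The strands contained in $I_{-\ell}$ cut the rectangles $Q_{0,a}$ into slabs of height $e^{-\ell+o(\ell)}$. Hence there are $e^{\ell+o(\ell)}$ such strands, each slab has area $e^{-\ell+o(\ell)}$, and
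\begin{equation}\label{gaps}
|y_i-y_j|\ge K^{-1-o(1)}\qquad\text{if }i,j\le K,\ i\ne j,\ b_i=b_j .
\end{equation}

Two surfaces of the leaf are related by a piecewise affine map with derivatives $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. This map stays uniformly bi-Lipschitz when $g_{-t}$, $t\ge0$, is applied to both surfaces. The plane $E_1\oplus E_2$ consists of the absolute classes with $\|v\|_{-t}\le e^{-\lambda_2t+o(t)}$, so it is almost everywhere constant on the leaf. The line $E_1$ is spanned by the class $\eta$ dual to $dy$, which satisfies $\langle\eta,w_i\rangle=y_i$. Complete $\eta$ to a basis $\eta,v_0$ of the plane. Since $E_2$ has zero holonomy, it is spanned by
\[v_0+\beta\eta,\qquad\beta=-\mathbf x(v_0)/\mathbf x(\eta).\]
Here $\mathbf x(\eta)=\pm1$ is the area, up to sign. As $\nu$ projects to $\mu$, the absolute periods of $\mathbf x$ obey no other equation on the leaf. So $\beta$ is a nonconstant affine function on the leaf, and it suffices to treat Lebesgue almost every $\beta$.

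Put $\delta=\epsilon/3$. Let $\Gamma_K(\beta)$ count the pairs $i,j$ as in \eqref{gaps} for which $|\langle v_0+\beta\eta,w_i-w_j\rangle|\le K^{-1+\delta}$. By \eqref{gaps}, summing a harmonic series for each $i$,
\[\int_\R\Gamma_K(\beta)\,d\beta=\sum_{i,j}\frac{2K^{-1+\delta}}{|y_i-y_j|}\le K^{1+\delta+o(1)} .\]
By the Borel--Cantelli lemma, for almost every $\beta$ we have $\Gamma_K(\beta)\le K^{1+2\delta}$ for all large powers of two $K$. Take the least such $K$ exceeding the number of strands in $I_{-\ell}$. The probability that two independent points have the same label $a_0$ and satisfy $|\zeta-\zeta'|\le2e^{-\ell}$ is then at most
\[(K+K^{1+2\delta})e^{-2\ell+o(\ell)}=e^{-(1-2\delta)\ell+o(\ell)} .\]
Dropping the condition on the labels costs a factor of at most $3d$. Indeed, cut $\R$ into intervals of length $2e^{-\ell}$, and let $p_{n,a}$ be the probability that $a_0=a$ and $\zeta$ lies in the $n$th interval. Then $\PP(|\zeta-\zeta'|\le2e^{-\ell})\le3\sum_n(\sum_ap_{n,a})^2\le3d\sum_{n,a}p_{n,a}^2$.
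\end{proof}

Write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. Given $D>0$, $t_0$ and $N$, recall that $Z=(a_{t_0},S_{t_0,N},a_N)$ and put
\[\iota(t)=\Inf(w_{t,t+D};Z\mid a_t,a_{t+D}),\qquad t_0\le t\le N-D .\]

\begin{lemma}\label{entropy}
Let $X$ be generic, let $K>0$, and let $L\ge\max(1,2D/(1-\alpha))$. Call $t$ \emph{bad} if $\|\gamma\|_t>K$ and $(g_tX,[\gamma])$ is not $(\epsilon,L)$-spread. Suppose that along some sequence $N\to\infty$ the bad times in $[0,N]$ have measure at most $4\epsilon N$. Then for every $t_0$, along this sequence,
\[\limsup\frac1N\int_{t_0+L}^{N-L}\iota(t)\,dt\le CD\Big(\epsilon+\frac1L\Big),\]
where $C$ depends only on $d$ and $\alpha$.
\end{lemma}
\begin{proof}
Write $S=S_{t_0,N}$. For an offset $\theta\in[0,L)$ consider the times $\tau_k=t_0+\theta+kL\le N$, $k\ge0$. In each block $[\tau_{k-1},\tau_k]$ call the final interval $[\tau_k-\ell,\tau_k]$ \emph{active}. Call the first $n=\lfloor(L-\ell)/D\rfloor$ consecutive intervals of length $D$ \emph{free}. The endpoints of all these intervals subdivide $[t_0,N]$. Let $\cL$ be the list of labels at the points of the subdivision, including $t_0$ and $N$. Let $\cW$ be the list of classes $w_{t,t+D}$ of the free intervals. By the Markov property, these classes are independent given $\cL$, and $\iota(t)\le\Inf(w_{t,t+D};Z\mid\cL)$. Hence
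\[\sum_{[t,t+D]\text{ free}}\iota(t)\le\Inf(\cW;Z\mid\cL)\le\Ent(S)-\Ent(S\mid\cL,\cW).\]
Let $G=\max_k\|\gamma\|_{\tau_k}$. Lemma~\ref{size} gives $\Ent(S)\le\log^+G+o(N)$. For $q\in\Z$ define the deficiency of the $q$th binary digit by
\[\delta_q=\log2-\Ent\big(\lfloor2^{-q}S\rfloor\ \big|\ \lfloor2^{-q-1}S\rfloor,\cL,\cW\big)\in[0,\log2].\]
The chain rule now gives, uniformly in $\theta$,
\begin{equation}\label{deficiency}
\sum_{[t,t+D]\text{ free}}\iota(t)\le\sum_{1\le2^q\le G}\delta_q+o(N).
\end{equation}

Apart from a number of terms bounded independently of $N$, each $q$ in this sum has $2^q>\max(K,\|\gamma\|_{\tau_0})$. It then satisfies $\|\gamma\|_{\tau_{k-1}}<2^q\le\|\gamma\|_{\tau_k}$ for some $k$ with $\|\gamma\|_{\tau_k}>K$. If $\tau_k$ is bad, the corresponding $q$ contribute at most $L+1$.

Otherwise $(g_{\tau_k}X,[\gamma])$ is spread. By the first inequality in Definition~\ref{spread}, the corresponding $q$ lie in the range $q_1\le q\le q_2$ defined by $e^{-\ell}\|\gamma\|_{\tau_k}\le2^q\le\|\gamma\|_{\tau_k}$. Let $\cW'$ be the list of the classes of all intervals of the subdivision except the $k$th active one. Then
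\[\sum_{q=q_1}^{q_2}(\log2-\delta_q)\ge\Ent\big(\lfloor2^{-q_1}S\rfloor\mid\cL,\cW'\big)-\Ent\big(\lfloor2^{-q_2-1}S\rfloor\mid\cL,\cW'\big).\]
Given $\cL$ and $\cW'$, the sum $S$ is a constant plus $S'=S_{\tau_k-\ell,\tau_k}$, and $S'$ has its law conditioned on two labels. By the second inequality in Definition~\ref{spread}, the last entropy is at most $\log(2e^{\epsilon\ell}+2)$. The other is at least $\Ent(\lfloor2^{-q_1}S'\rfloor)-2\log d-\log2$. The entropy of a distribution $(p_i)$ is at least $-\log\sum p_i^2$, so the third inequality gives $\Ent(\lfloor2^{-q_1}S'\rfloor)\ge(1-\epsilon)\ell$. As $(q_2-q_1)\log2\le\ell$, we conclude that $\sum_{q_1}^{q_2}\delta_q\le2\epsilon L+C'$, with $C'$ depending only on $d$.

Thus the right side of \eqref{deficiency} is at most
\[(2\epsilon L+C')N/L+(L+1)\,\#\{k:\tau_k\text{ bad}\}+o(N).\]
Integrating over $\theta\in[0,L)$ gives
\[n\int_{t_0+L}^{N-L}\iota(t)\,dt\le(2\epsilon L+C')N+4\epsilon(L+1)N+o(N).\]
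Since $n\ge(1-\alpha)L/(2D)$, the lemma follows.
\end{proof}

For $\xi\in\T$ let $\rho_t(\xi)$ be the distance in the norm $\|\cdot\|_t$ from $\xi\gamma$ to $H_1(M,\Sigma;\Z)$. Define the set of \emph{resonant frequencies}
\[\Xi_N(\kappa,r)=\big\{\xi\in\T:\ |\{t\in[0,N]:\rho_t(\xi)\ge r\}|\le\kappa N\big\}.\]
We write $\|\xi\|_\T$ for the distance from $\xi$ to $0$ in $\T$.

\begin{proposition}\label{concentrate}
Let $X_j$ be marked surfaces without horizontal saddle connections such that $\nu_{X_j}\to\nu$, and let $\gamma_j$ define recurrent covers of them. Let $B_j\subset\R$ be bounded sets of positive measure, and let $\kappa,r>0$. For every large $j$ there is $s\in B_j$ such that $u_sX_j$ is generic and, on this surface, for every $t_0$ there are arbitrarily large $N$ with
\[\varsigma_{t_0,N}\big(\Xi_N(\kappa,r)\big)\ge0.9 .\]
\end{proposition}
\begin{proof}
By Lemma~\ref{generate} we can choose $D$, $C_1$ and an open set $U$ with $\nu(U)>1-\kappa/40$ on which the following hold: the conclusion of that lemma is true for this $D$; each event $\{a_0=a,\ w_{0,D}=w,\ a_D=a'\}$ used there has probability at least $1/C_1$; and the basis of $H_1(M,\Sigma;\Z)$ dual to $(c_i)$ has norms at most $C_1$.

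Let $\epsilon>0$ be small in terms of $d,\alpha,D,C_1,\kappa,r$. By Proposition~\ref{transversal}, there are $L\ge\max(1/\epsilon,2D/(1-\alpha))$ and an open set $\hat U$ of $(\epsilon,L)$-spread pairs in the projective bundle of $\ker(\hol)$ such that $\nu\{X:(X,E_2)\in\hat U\}>1-\epsilon$.

We first find $s$ for which Lemma~\ref{entropy} applies. Let $\hat\nu_j$ be a limit point, as $T\to\infty$, of
\[\frac1{T|B_j|}\int_{B_j}\int_0^T\delta_{(g_tu_sX_j,[\gamma_j])}\,dt\,ds .\]
It projects to $\nu_{X_j}$ by (F2). It is $P$-invariant, because $u_{s'}g_tu_s=g_tu_{s+s'e^{-2t}}$ and translation is continuous in $L^1(\R)$. Let $\hat\nu'_j$ be its restriction to the closed invariant set $\{\partial v=0\}$. By ergodicity, $\hat\nu_j'$ projects to $\nu_{X_j}$ times a constant in $[0,1]$. Any limit point of the $\hat\nu'_j$ is therefore a $P$-invariant measure on the projective bundle of $H^{(0)}$ which projects to $\nu$ times a constant in $[0,1]$. Forgetting the marked points and applying (F4), we see that it is carried by $E_2$. So for large $j$ the complement of $\hat U$ has $\hat\nu'_j$-measure less than $\epsilon$. Also $\nu_{X_j}(U)>1-\kappa/40$ for large $j$.

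Fix such a $j$. For large $K$ the closed set
\[\{(X,[v])\notin\hat U:\ K|\partial v|\le|\partial\gamma_j|\,\|v\|_X\}\]
has $\hat\nu_j$-measure less than $2\epsilon$. It contains $(g_tu_sX_j,[\gamma_j])$ at every bad time. By Fatou's lemma there is $s\in B_j$ such that $X=u_sX_j$ is generic and satisfies the hypothesis of Lemma~\ref{entropy} with $\gamma=\gamma_j$.

Now fix $t_0$, and suppose that $g_tX\in U$ with $t_0\le t\le N-D$. Let $m_{aa'}$ be the law of $Z$ given $(a_t,a_{t+D})=(a,a')$, and let $m_{awa'}$ be its law given in addition $w_{t,t+D}=w$. For the values $w$ used in the definition of $U$, Pinsker's inequality gives $\|m_{awa'}-m_{aa'}\|_1\le\sqrt{2C_1\iota(t)}$. By the Markov property, replacing $w$ by $w+c_i$ translates $m_{awa'}$ by $\langle\gamma,c_i\rangle$. Averaging over $a$ and $a'$, we obtain
\[\|m-m^{\langle\gamma,c_i\rangle}\|_1\le2\sqrt{2C_1\iota(t)},\qquad i=1,\dots,d .\]
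Moreover $\rho_t(\xi)\le C_1\sum_i\|\xi\langle\gamma,c_i\rangle\|_\T$. By \eqref{hellinger} and Chebyshev's inequality, $\varsigma_{t_0,N}\{\rho_t\ge r\}\le C_2\sqrt{\iota(t)}$, where $C_2$ depends only on $C_1,d,r$. Lemma~\ref{entropy} and Jensen's inequality then give, along a sequence $N\to\infty$,
\[\frac1N\int_0^N\varsigma_{t_0,N}\{\rho_t\ge r\}\,dt\le\frac\kappa{40}+C_2\sqrt{2CD\epsilon}+o(1)<\frac\kappa{10},\]
by the choice of $\epsilon$. Markov's inequality finishes the proof.
\end{proof}

Splitting a sum into one part of nearly full dimension and another which supplies Fourier information follows Shmerkin's work on Bernoulli convolutions \cite{Sh}. Conditioning to create independence appears in \cite{SSS}, and adding entropies over scales in \cite{HS}. The integration over $\beta$ is Kaufman's proof of Marstrand's projection theorem \cite{Ka}. The passage from a stratum to nearby orbit closures through $P$-invariant measures is the method of \cite{BEW}.

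\section{Ergodic Covers and Staircases}

\begin{theorem}\label{main}
Let $\cH$ be a component of a stratum of genus $g\ge2$. There is a finite union $\cE$ of proper affine submanifolds of $\cH$ such that for every $M\in\cH\setminus\cE$:
\begin{enumerate}
\item if $g\ge3$, every recurrent $\Z$-cover of $M$, branched over any finite set or unramified, is ergodic in almost every direction;
\item if $g=2$, every ramified recurrent $\Z$-cover of $M$ is ergodic in almost every direction.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\cE$ be the closure of the set of surfaces having a cover which violates the conclusion. It is $SL_2(\R)$-invariant, so by (F1) we need only show that $\cE\ne\cH$.

Suppose that $\cE=\cH$. Enumerate the proper affine submanifolds, which are closed and nowhere dense, and choose $M_j$ outside the first $j$ of them with a violating cover $(X_j,\gamma_j)$. By (F1), $\nu_{M_j}\to\mu$. By Theorem~\ref{many}, the number of branch points is bounded. Passing to a subsequence, we may assume that the $X_j$ lie in one stratum, that $\nu_{X_j}$ converges to an affine measure $\nu$ projecting to $\mu$, and that the covers are all ramified or all unramified. Rotate $X_j$ so that it has no horizontal saddle connection. There is a bounded set $B_j$ of positive measure such that $\Ess=\{0\}$ on $u_sX_j$ for all $s\in B_j$.

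We claim that there are $\kappa,r>0$ and integers $\sigma_j\ne0$ such that, for large $j$ and almost every $s$, on $u_sX_j$ we have
\begin{equation}\label{resonant}
\Xi_N(\kappa,r)\subset\{\xi:\|\sigma_j\xi\|_\T<1/100\}\quad\text{for all large }N .
\end{equation}
If the covers are unramified, then $g\ge3$, and this is Proposition~\ref{EK} with $\sigma_j=1$. If they are ramified, let $\sigma_j$ be a nonzero coefficient of $\partial\gamma_j$, and let $\kappa=1/4$. Take a compact set $\mathcal K$ whose interior has $\nu$-measure greater than $1/2$. Take $r$ so small that, on $\mathcal K$, every class of norm less than $r$ has boundary coefficients of modulus less than $1/100$. Let $j$ be large, let $u_sX_j$ be generic, and let $N$ be large. For $\xi\in\Xi_N(\kappa,r)$ there is a time $t$ with $g_tu_sX_j\in\mathcal K$ and $\rho_t(\xi)<r$. Taking boundaries gives \eqref{resonant}.

Remove from $B_j$ the null set on which \eqref{resonant} fails, and apply Proposition~\ref{concentrate}. For a large $j$ we obtain $s\in B_j$ such that for every $t_0$ and some $N>t_0$,
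\[\int_\T|1-e^{2\pi i\sigma_j\xi}|^2\,d\varsigma_{t_0,N}(\xi)\le4\cdot0.1+(2\pi/100)^2<1 .\]
Lemma~\ref{zerotwo} gives $\Ess\ne\{0\}$, a contradiction.
\end{proof}

A cover which is not recurrent has nonzero drift in almost every direction. So for $g\ge3$ and $M\notin\cE$, a $\Z$-cover of $M$ is ergodic in almost every direction if and only if $\hol(\gamma)=0$. The $\Z$-periodic generalized staircases of \cite{RT} are defined by two parallel cuts of equal length and opposite sign, so their holonomy vanishes. Every connected staircase of this kind over such an $M$ is therefore ergodic in almost every direction. No single-cylinder direction is needed, and the cuts may end at cone points.

\begin{corollary}
In each $\cH$, the proportion of square-tiled surfaces with at most $n$ squares which satisfy the conclusion of Theorem~\ref{main} tends to one. In $\cH(2)$ and in $\cH^{hyp}(4)$, the conclusion holds for every surface outside finitely many closed orbits.
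\end{corollary}
\begin{proof}
The set $\cE$ is closed and $\mu$-null, and the square-tiled surfaces with at most $n$ squares, rescaled to area one, equidistribute for $\mu$ (see \cite{EO}). In the two components named, every proper affine submanifold is a closed orbit \cite{Mc,NW}.
\end{proof}

\begin{example}
Let $M$ be square-tiled of genus two. Its unramified recurrent $\Z$-covers are non-ergodic in almost every direction \cite[Thm.~1.4]{FU}. Such surfaces are dense, so the word ``ramified'' cannot be removed from (2). Now pull one of these covers back to an unramified cover $M'$ of $M$ of degree $g-1$, and take a connected component. This is a recurrent $\Z$-cover of a surface of genus $g$ which is non-ergodic in almost every direction. So in every genus $g\ge3$ there is a stratum in which $\cE$ must be nonempty.
\end{example}

Our proofs give no effective description of $\cE$ or of $k(g)$. We do not know whether a ramified recurrent cover of a surface in $\cE$ can fail to be ergodic for a positive measure set of directions. We also leave open the unramified covers of genus two surfaces which do not cover a torus.

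\appendix
\section{Lattice points near a line}

Here we prove \eqref{resonant} for unramified covers. The argument is of Erd\H os--Kahane type, as in \cite{BS}. The idea of following the distance from a lattice point to a line comes from the proof of weak mixing by Avila and Forni \cite{AF}.

Assume that $g\ge3$ and put $c=\lambda_3/2$. We use the Hodge norm $|\cdot|_M$ on $H_1(M;\R)$. It is Euclidean and continuous, and $|v|_{AM}\le\|A\|\,|v|_M$ for $A\in SL_2(\R)$ \cite{Fo}.

\begin{lemma}\label{expand}
For every $\eta>0$ and all large $\tau$ there is an open set $U\subset\cH$ with $\mu(U)>1-\eta$ and the following property. Let $M\in U$, $0\ne\gamma\in H^{(0)}$ and $z\in H_1(M;\R)$. For all $s\in[-1,1]$ outside a set of measure $\eta$, passing from $M$ to $g_\tau u_sM$ multiplies both $|\gamma|$ and $\dist(z,\R\gamma)$ by at least $4e^{c\tau}$.
\end{lemma}
\begin{proof}
Let $\mathbf H$ be $H^{(0)}$ or $\Lambda^2_0$. Its top exponent $\lambda$ is $\lambda_2$ or $\lambda_2+\lambda_3$ respectively. Put $f_\tau(M,v,s)=\tau^{-1}\log(|v|_{g_\tau u_sM}/|v|_M)$, and choose measurably a line $v(M)$ minimizing $\int_{-1}^1f_\tau\,ds$. Consider the law of $g_tu_s(M,v(M))$, where $M$ has law $\mu$, and $s\in[-1,1]$ and $t\in[0,\tau]$ are uniform. Its limit points as $\tau\to\infty$ are $P$-invariant lifts of $\mu$. By (F4), the bounded continuous function $\log(|v|_{g_1M}/|v|_M)$ has integral $\lambda$ for each of them. So the mean of $f_\tau(M,v(M),s)$ tends to $\lambda$. On the other hand, $F_\tau=\max_vf_\tau$ tends to $\lambda$ in $L^1(d\mu\,ds)$. Since $|f_\tau-\lambda|\le(F_\tau-f_\tau)+|F_\tau-\lambda|$, the continuous functions
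\[M\mapsto\max_v\int_{-1}^1|f_\tau(M,v,s)-\lambda|\,ds\]
tend to $0$ in $L^1(\mu)$. Let $U$ be the set where both are less than $c\eta/12$. On $U$, each vector satisfies $|f_\tau-\lambda|\le c/4$ outside a set of $s$ of measure $\eta/3$.

The symplectic complement of $H^{(0)}$ is Hodge orthogonal to $H^{(0)}$, and on it the norm is $|\hol|$. Let $z^0$ be the component of $z$ in $H^{(0)}$. Let $\pi$ be the projection of $\Lambda^2H^{(0)}$ to $\Lambda^2_0$ along the symplectic bivector; it is equivariant and orthogonal. A unit decomposable bivector has component at most $(g-1)^{-1/2}\le2^{-1/2}$ along the symplectic one. Hence, with absolute constants,
\[\dist(z,\R\gamma)\asymp|\hol(z)|+\frac{|\pi(z^0\wedge\gamma)|}{|\gamma|}.\]
Outside a set of $s$ of measure $2\eta/3$, both $|\gamma|$ and the second term grow by at least $e^{3c\tau/2}$. Outside a set of measure $\eta/3$, the planar vector $\hol(z)$ grows by at least $\eta e^\tau/100$. The lemma follows for large $\tau$.
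\end{proof}

\begin{proposition}\label{EK}
There are $\kappa,r>0$ such that the following holds whenever $\nu_M$ is close enough to $\mu$. If $\gamma\in H_1(M;\Z)$ is primitive and $\hol(\gamma)=0$, then for almost every $s$, on $u_sM$ we have $\Xi_T(\kappa,r)\subset\{\|\xi\|_\T<1/100\}$ for all large $T$.
\end{proposition}
\begin{proof}
Put $\eta=c^2/200$. Take $\tau\ge1$ and $U$ from Lemma~\ref{expand}, with $b=e^{2\tau}$ an integer, and assume that $\nu_M(U)>1-\eta$. Replacing $M$ by $u_kM$, $k\in\Z$, we may take $s$ uniform in $[0,1)$. Let $s_n$ be its truncation to $n$ digits in base $b$. Let $|\cdot|_n$ be the Hodge norm of $g_{n\tau}u_{s_n}M$, and let $\Delta_n(z)$ be the distance from $z$ to $\R\gamma$ in this norm. Consecutive norms differ by a factor of at most $b$. The norm $|\cdot|_n$ is within a factor $2$ of that of $g_{n\tau}u_{s'}M$ for every $s'$ with $s'_n=s_n$.

\emph{Successful steps.} Call $n$ \emph{typical} if one of these surfaces $g_{n\tau}u_{s'}M$ lies in $U$. By (F2), almost surely at most $\eta N$ of the steps $n<N$ are not typical, for large $N$. Step $n$ \emph{succeeds for $z$} if $\Delta_{n+1}(z)\ge e^{c\tau}\Delta_n(z)$, and is \emph{expanding} if $|\gamma|_{n+1}\ge e^{c\tau}|\gamma|_n$. By Lemma~\ref{expand}, given the first $n$ digits, a typical step has each property with probability at least $1-\eta$. So if $z_n$ depends only on the first $n$ digits, Azuma's inequality gives
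\begin{equation}\label{azuma}
\mathrm{Prob}\,(\text{more than }2\eta N\text{ typical steps }n<N\text{ fail for }z_n)\le e^{-\eta^2N/2}.
\end{equation}
In the same way, almost surely at most $3\eta N$ steps $n<N$ are not expanding, for large $N$. In particular $|\gamma|_n\to\infty$.

Call $n$ a \emph{record} if $|\gamma|_n=\max_{k\le n}|\gamma|_k$. The nonnegative quantity $\log(\max_{k\le n}|\gamma|_k/|\gamma|_n)$ increases only at non-expanding steps, and then by at most $2\tau$. It decreases by at least $c\tau$ at an expanding step which does not end at a record. So at most $3\eta(1+2/c)N\le9\eta N/c$ times $n\le N$ are not records.

\emph{Counting itineraries.} Fix $\kappa_1\in(0,\eta)$ with $h(\kappa_1)+4g\kappa_1\log b<\eta^2/4$. Given $r_1>0$, call $n$ \emph{close} for $\xi\in[0,1]$ if all nonzero classes in $H_1(M;\Z)$ have $|\cdot|_n\ge4br_1$, and there is $z_n\in H_1(M;\Z)$, necessarily unique, with $|\xi\gamma-z_n|_n<r_1$.

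Take a compact set $\mathcal K$ whose interior has $\mu$-measure greater than $1-\kappa_1/4$, and assume the same inequality for $\nu_M$. Choose $r_1$, and then $r$, so small that $n$ is close whenever some $t\in[n\tau,(n+1)\tau]$ has $g_tu_sM\in\mathcal K$ and $\rho_t(\xi)<r$. (An integral relative class that near to $\xi\gamma$ has zero boundary, so it is absolute.) Put $\kappa=\kappa_1/4$ and $N=\lfloor T/\tau\rfloor-1$. Almost surely, for large $T$, every $\xi\in\Xi_T(\kappa,r)$ has at most $\kappa_1N$ times $n\le N$ which are not close.

If $n<n'$ are consecutive close times, then $|z_{n'}-z_n|_n<2r_1b^{n'-n}$. So $z_{n'}=z_n$ when $n'=n+1$. In general, by comparing volumes, $z_{n'}-z_n$ is among the $b^{2g(n'-n)}$ shortest integral classes for $|\cdot|_n$, with ties broken in a fixed order. At the first close time $n_1$ we have $|z_{n_1}|_0\le|\gamma|_0+r_1b^{n_1}$, which leaves $O(b^{2gn_1})$ possibilities.

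The \emph{itinerary} of $\xi$ consists of the set of close times $n\leq N$, the class $z_{n_1}$, and the ranks of the differences $z_{n'}-z_n$ across gaps $n'-n\ge2$. The number of possible itineraries is $O(e^{h(\kappa_1)N}b^{4g\kappa_1N})=O(e^{\eta^2N/4})$. A fixed itinerary defines classes $z_n$ for every $s$, depending only on the first $n$ digits; we put $z_n=0$ at the times it does not list. By \eqref{azuma} and the Borel--Cantelli lemma, almost surely the following holds for large $T$: for every $\xi\in\Xi_T(\kappa,r)$, at most $3\eta N$ close steps $n<N$ fail for $z_n$.

\emph{Conclusion.} Fix such an $s$, and suppose that $\xi\in\Xi_T(\kappa,r)$ has $\|\xi\|_\T\ge1/100$. Since $\gamma$ is primitive, the $|\cdot|_0$-distance from $\xi\gamma$ to the lattice is at least some $\epsilon_0>0$ independent of $\xi$. Choose $n_0$ such that $r_1|\gamma|_0\le\epsilon_0|\gamma|_n/2$ for $n\ge n_0$. Let $\mathcal T$ be the set of close records in $[n_0,N]$.

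For $n'\in\mathcal T$ let $\xi'\gamma$ be the orthogonal projection of $z_{n'}$ to $\R\gamma$ for $|\cdot|_{n'}$. Then $|\xi-\xi'|\,|\gamma|_{n'}<r_1$, so for $n\le n'$
\[|z_{n'}-\xi\gamma|_n\le b^{n'-n}\Delta_{n'}(z_{n'})+r_1|\gamma|_n/|\gamma|_{n'} .\]
Taking $n=0$ gives $\Delta_{n'}(z_{n'})\ge b^{-n'}\epsilon_0/2$. If $n\in\mathcal T$ and $z_n\ne z_{n'}$, the left side is at least $3r_1$, while the last term is at most $r_1$ because $n'$ is a record. As $\Delta_n(z_n)<r_1$, we get
\[\Delta_{n'}(z_{n'})\ge b^{-(n'-n)}\Delta_n(z_n).\]
This also holds trivially when $z_n=z_{n'}$.

Thus, along $\mathcal T$, the quantity $\log\Delta_n(z_n)$ loses at most $2\tau$ per step. It gains at least $c\tau$ at each step with $n,n+1\in\mathcal T$ which succeeds for $z_n$. For large $N$ the number of other steps is at most
\[2(n_0+\kappa_1N+9\eta N/c)+3\eta N\le cN/4 .\]
At the last element $n$ of $\mathcal T$ we therefore have
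\[\log r_1>\log\Delta_n(z_n)\ge\log(\epsilon_0/2)+c\tau(1-c/4)N-c\tau N/2 .\]
This is impossible once $T$ exceeds a bound independent of $\xi$.
\end{proof}

\end{document}
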